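\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\CA}{{\mathcal A}}
\newcommand{\CE}{{\mathcal E}}
\newcommand{\CX}{{\mathcal X}}
\newcommand{\CZ}{{\mathcal Z}}
\newcommand{\LD}{{\mathfrak D}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Critical energies, homogeneity and Deift's conjecture]{Critical energies, homogeneous spectrum and Deift's conjecture for quasi-periodic Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For analytic one-frequency Schr\"odinger operators with any irrational frequency, we prove that the absolutely continuous spectrum has Lebesgue density zero at every critical energy, and that the whole spectrum does when the acceleration is one. This gives converses, valid for every analytic potential, to theorems of Leguil--You--Zhao--Zhou. If $\beta(\alpha)=0$, the zero set of the Lyapunov exponent is homogeneous exactly when there is no critical energy, and Deift's conjecture for the Toda hierarchy holds exactly for subcritical data. We also show that a question of Damanik--Goldstein--Schlag--Voda on homogeneity has a negative answer in general.
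\end{abstract}

\maketitle

\section{Introduction and main results}

Let $\alpha\in\R\setminus\Q$ and $V\in C^\omega(\T,\R)$, where $\T=\R/\Z$. This paper is about the operators
\[
(H_\theta\psi)_n=\psi_{n+1}+\psi_{n-1}+V(\theta+n\alpha)\psi_n,\qquad \psi\in\ell^2(\Z).
\]
We write $\Sigma=\Sigma_{V,\alpha}$ for their common spectrum and $N$ for the integrated density of states. For $k\neq0$, the gap on which $N\equiv k\alpha$ mod $\Z$ is denoted by $G_k$. Let $L(E,y)$ be the Lyapunov exponent of the cocycle $(\alpha,S_E^V(\cdot+iy))$, where
\[
S^V_E=\begin{pmatrix}E-V&-1\\1&0\end{pmatrix},
\]
and put $L(E)=L(E,0)$. Avila \cite{Av} proved that the \emph{acceleration}
\[
\omega(E)=\lim_{y\downarrow0}\frac{L(E,y)-L(E)}{2\pi y}
\]
is a non-negative integer. An energy $E\in\Sigma$ is \emph{supercritical} if $L(E)>0$, \emph{subcritical} if $L(E)=\omega(E)=0$, and \emph{critical} if $L(E)=0<\omega(E)$. We call $V$ \emph{subcritical} if all energies in $\Sigma$ are subcritical, and \emph{acritical} if none is critical. The compact set
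\[
\CZ=\{E\in\R: L(E)=0\}\subset\Sigma
\]
contains the absolutely continuous spectrum, which is its essential closure.

Typical potentials are acritical \cite{Av}. For these, Leguil--You--Zhao--Zhou \cite{LYZZ} proved exponential decay of the subcritical gaps and homogeneity of the spectrum, and for subcritical potentials they proved the discrete version of Deift's conjecture. Their method, almost reducibility, stops at the critical energies. We show that the conclusions themselves stop there.

\subsection{The spectrum near a critical energy}

We say that a bounded Borel set $Z\subset\R$ is \emph{sparse} at $E_0$ if
\[
\int_Z\frac{dE}{|E-E_0|}<\infty .
\]
This implies $|Z\cap(E_0-\epsilon,E_0+\epsilon)|=o(\epsilon)$ as $\epsilon\to0$. Our main result needs no arithmetic condition and no assumption on the analytic potential.

\begin{theorem}\label{main}
Let $\alpha\in\R\setminus\Q$ and $V\in C^\omega(\T,\R)$, and let $E_0$ be a critical energy. Then the set
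\[
\CZ\ \cup\ \{E\in\Sigma:\ \omega(E)=\omega(E_0)\}
\]
is sparse at $E_0$. In particular, the whole spectrum is sparse at $E_0$ if $\omega(E_0)=1$, or if $L$ vanishes on $\Sigma$ near $E_0$.
\end{theorem}

A mobility edge, that is, a limit of both subcritical and supercritical energies, is critical. So the absolutely continuous spectrum always reaches a mobility edge with density zero. When the acceleration is one, so does the spectrum on the other side.

Let us compare this with what was known. For the almost Mathieu potential $2\lambda\cos2\pi\theta$ one has the Aubry--Andr\'e formula $|\Sigma|=4\,|1-|\lambda||$, whose proof was completed in \cite{La,JK02,AK}. It says that the spectrum loses its measure as criticality is approached. Finer bounds at criticality were obtained for this model by Jitomirskaya--Krasovsky \cite{JK}, and for extended Harper operators by Becker--Jitomirskaya--Krasovsky \cite{BJK}. These results rest on the special form of the operators. For general $V$, it follows from the work of Avila--Fayad--Krikorian \cite{AFK} that the critical energies form a Lebesgue null set. That statement carries no information about the non-critical spectrum next to a critical energy. Theorem \ref{main} is a local form of the Aubry--Andr\'e phenomenon for all analytic potentials. By the Lebesgue density theorem it also reproves the null set statement, without renormalization or KAM theory.

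\subsection{Homogeneous spectrum and decay of the gaps}

A compact set $Z\subset\R$ is \emph{homogeneous} if there is $c>0$ such that $|Z\cap(E-\epsilon,E+\epsilon)|\ge c\,\epsilon$ for all $E\in Z$ and $0<\epsilon\le1$. We count the empty set as homogeneous. Let $\|\cdot\|_\T$ be the distance to $\Z$, and let $\beta(\alpha)=\limsup_{k\to\infty}k^{-1}\ln\|k\alpha\|_\T^{-1}$. We write $\alpha\in{\rm SDC}$ if $\|k\alpha\|_\T\ge c\,k^{-1}(\ln k)^{-C}$ for some $c,C>0$ and all $k\geq2$.

\begin{theorem}\label{homog}
Let $\beta(\alpha)=0$ and $V\in C^\omega(\T,\R)$.
\begin{enumerate}
\item The set $\CZ$ is homogeneous if and only if $V$ is acritical.
\item If $L=0$ on $\Sigma$, the following are equivalent:
\begin{enumerate}
\item $V$ is subcritical;
\item $\Sigma$ is homogeneous;
\item there are $C,\vartheta>0$ such that $|G_k|\le Ce^{-\vartheta|k|}$ for all $k\neq0$.
\end{enumerate}
\item If $\alpha\in{\rm SDC}$ and $\omega\le1$ on $\Sigma$, then $\Sigma$ is homogeneous if and only if $V$ is acritical.
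\end{enumerate}
\end{theorem}

The implications that start from acriticality or subcriticality are due to \cite{LYZZ} and, in the supercritical regime, to Damanik--Goldstein--Schlag--Voda \cite{DGSV}. The reverse implications are new, and they hold for every irrational $\alpha$. Part (3) covers the Type I operators of Ge--Jitomirskaya--You \cite{GJY}. Some arithmetic condition is needed for the equivalences, since Avila--Last--Shamis--Zhou \cite{ALSZ} found non-critical almost Mathieu operators with $\beta(\alpha)>0$ and non-homogeneous spectrum.

Problem 1 of \cite{DGSV}, in the form in which it is stated in \cite{LYZZ}, asks whether $\Sigma_{\lambda V,\alpha}$ is homogeneous for $0<|\lambda|<\lambda_0$, if $\alpha$ is Diophantine and the Lyapunov exponent vanishes on the spectrum for all these $\lambda$. It is answered in \cite{LYZZ} in the absence of critical energies. Without that restriction the answer is negative.

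\begin{theorem}\label{example}
There is an open interval of frequencies with the following property. For every irrational $\alpha$ in it, there are a real trigonometric polynomial $V$ and $\lambda_1\in(0,1)$ such that the Lyapunov exponent of $\lambda V$ vanishes on $\Sigma_{\lambda V,\alpha}$ for all $|\lambda|\le1$, but $\Sigma_{\lambda_1V,\alpha}$ is not homogeneous.
\end{theorem}

\subsection{Deift's conjecture}

Deift \cite{De} asked whether almost periodic initial data for the KdV equation evolve almost periodically in time. This is true for small analytic quasi-periodic data with Diophantine frequency \cite{BDGL}. It is false for certain continuous data \cite{CKV} and for certain smooth limit-periodic data \cite{Zh}. The discrete version concerns Jacobi matrices $(J\psi)_n=a_{n-1}\psi_{n-1}+b_n\psi_n+a_n\psi_{n+1}$ and the flows
\begin{equation}\label{lax}
\dot J=[\,f(J)_>-f(J)_<\,,\,J\,],\qquad J(0)=H_\theta .
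\end{equation}
Here $f$ is a real function, and the subscripts denote the strictly upper and strictly lower triangular parts. The choice $f(x)=x$ is the Toda lattice, and the polynomials $f$ give the Toda hierarchy. We write $J^f$ for the image of $J$ under the time one map. Almost periodicity in time is meant in the sense of Bohr, with values in $\ell^\infty(\Z)\times\ell^\infty(\Z)$.

\begin{theorem}\label{deift}
Let $\beta(\alpha)=0$, $V\in C^\omega(\T,\R)$ and $\theta\in\T$. The following are equivalent.
\begin{enumerate}
\item $V$ is subcritical.
\item The solution of \eqref{lax} is almost periodic in time for every real entire $f$.
\item The solution of \eqref{lax} is almost periodic in time for a non-meager set of $f$ in the Fr\'echet space of real entire functions.
\item The orbit $\{H_\theta^f: f\in\R[x]\}$ of the Toda hierarchy is relatively compact in the operator norm.
\end{enumerate}
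\end{theorem}

The implication $(1)\Rightarrow(2)$ is obtained in \cite{LYZZ} from the theory of Sodin--Yuditskii \cite{SY} and Vinnikov--Yuditskii \cite{VY}. We prove $(3)\Rightarrow(4)\Rightarrow(1)$ for every irrational $\alpha$. Thus one critical energy destroys the almost periodicity of the hierarchy, even if all other energies are subcritical.

Two questions are not settled here. If $\omega(E_0)\geq2$, Theorem \ref{main} says nothing about nearby supercritical energies of smaller acceleration, so we do not know whether the assumption $\omega\le1$ can be removed from Theorem \ref{homog}(3). Also, Theorem \ref{deift} treats the hierarchy as a whole and generic single flows. It does not decide the particular flow $f(x)=x$ for data that are not subcritical.

\subsection{Ideas of the proofs}

A critical cocycle is uniformly hyperbolic on a circle $\Im\theta=y_0>0$, and there its Green's function is explicit. The task is to bring this information down to real phases.

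We view $L(E)$ as the logarithm of the Fuglede--Kadison determinant of $H-E$. This logarithm is convex under imaginary translations of the phase, and also under imaginary gauge transformations. Each tangent line therefore gives a lower bound for $L(E)$. The two sets in Theorem \ref{main} are sets of energies at which such a bound is attained. In Section \ref{sec_contact} we perturb $H$ by $i\varepsilon W$ with $W\geq0$, and deduce that on such a set the complexified resolvent, tested against $W$, is bounded in $L^1(dE)$ by the trace of $W$. The model for this estimate is the Deift--Simon inequality \cite{DS} of Kotani theory. A Kotani theory for the dual operator was developed in \cite{GJY}.

The bound does not depend on the range or on the analytic norm of $W$. In Section \ref{sec_main} we take for $W$ a Fej\'er kernel in the unitary operator $e^{2\pi i\omega\theta}U$, where $U$ is the shift. For the almost Mathieu operator this is the diagonal magnetic translation that underlies the chiral gauge of \cite{JK}. On the circle $\Im\theta=y_0$, the growth of its negative powers exactly cancels the decay of the Green's function at $E_0$. This produces a pole at $E_0$, which must then be integrable over the two sets.

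Section \ref{sec_homog} contains the applications to homogeneity. In Section \ref{sec_deift} we show that a compact orbit of the hierarchy is incompatible with a sparse point. It is known that reflectionless measures can have atoms exactly at the sparse points of their support \cite{PR}, and that almost periodicity can fail on non-homogeneous sets \cite{VoY}. We have to find such an atom inside the given orbit closure. For this we minimize a quadratic function of the matrix entries and compute its second variation.

\section{Preliminaries}

A \emph{Herglotz function} is a holomorphic function with non-negative imaginary part on the upper half-plane. For a holomorphic function $F$ we put $F^*(\theta,E)=\overline{F(\bar\theta,\bar E)}$.

\subsection{Global theory}\label{sec_global}

We use the following facts from \cite{Av,AJS,BJ,AS}. For rational $\alpha$, the exponent $L(E,y)$ is averaged over the phase, and $\Sigma_{V,\alpha}$ is the union of the spectra of all $H_\theta$.

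\begin{enumerate}
\item[(G1)] For irrational $\alpha$, the function $y\mapsto L(E,y)$ is even, convex and piecewise affine, with slopes in $2\pi\Z$. Moreover, $L$ is continuous and $\omega$ is upper semicontinuous in $(E,V)$.
\item[(G2)] For irrational $\alpha$, if $L(E,\cdot)$ is positive and affine near $y$, then $(\alpha,S_E^V(\cdot+iy))$ is uniformly hyperbolic. In particular, $E\in\Sigma$ is subcritical as soon as $\omega(E)=0$.
\item[(G3)] Uniform hyperbolicity is an open condition on the frequency and the cocycle, also at rational frequencies. Where it holds, the Lyapunov exponent is continuous and the invariant directions are holomorphic in $(\theta,E)$.
\item[(G4)] $L(E,y)$ is upper semicontinuous in $(\alpha,E,V)$, and $\Sigma_{V,\alpha}$ is continuous in $(\alpha,V)$ for the Hausdorff metric.
\end{enumerate}

It follows that the subcritical potentials form an open set. We also use the Thouless formula $L(E)=\int\ln|E-E'|\,dN(E')$. The measure $dN$ has no atoms, and its support is $\Sigma$.

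\subsection{Acritical potentials}

\begin{theorem}[\cite{LYZZ}, Theorems 1.3, 1.4 and Section 8; \cite{DGSV}, Theorem H]\label{known}
Let $\beta(\alpha)=0$ and let $V$ be acritical.
\begin{enumerate}
\item There is $c>0$ such that $|\Sigma\cap(E-\epsilon,E+\epsilon)|\geq c\,\epsilon$ for all subcritical $E$ and $0<\epsilon\le1$. If $\alpha\in{\rm SDC}$, this holds for all $E\in\Sigma$.
\item If $V$ is subcritical, then $|G_k|\le Ce^{-\vartheta|k|}$ for some $C,\vartheta>0$, and the solution of \eqref{lax} is almost periodic in time for every real entire $f$.
\end{enumerate}
\end{theorem}

Theorems 1.3 and 1.4 of \cite{LYZZ} are stated for typical potentials. Typicality enters their proofs only through acriticality, which makes the subcritical and the supercritical parts of $\Sigma$ compact.

\subsection{Covariant operators and their determinants}

Let $\CA$ be the von Neumann algebra of bounded measurable families $A(\theta)$, $\theta\in\T$, of operators on $\ell^2(\Z)$ with $A_{m+1,n+1}(\theta)=A_{mn}(\theta+\alpha)$. It has the trace $\tau(A)=\int_\T A_{00}(\theta)\,d\theta$. A function $f$ on $\T$ is identified with the diagonal matrix with entries $f(\theta+n\alpha)$. With $(U\psi)_n=\psi_{n+1}$ we have $H=U+U^{-1}+V$.

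The logarithm of the Fuglede--Kadison determinant \cite{FK} is
\[
\LD(A)=\inf_{\delta>0}\tfrac12\,\tau\ln(A^*A+\delta).
\]
It is upper semicontinuous in norm, and satisfies $\LD(A^*)=\LD(A)$ and $\LD(AB)=\LD(A)+\LD(B)$. If $K$ has spectral radius less than one, then $\LD(1+K)=\Re\tau\ln(1+K)$. If $A(w)$ is holomorphic in $w$, then $\LD(A(w))$ is subharmonic \cite{Br,RV}. By the Thouless formula, $\LD(H-E)=L(E)$.

We use two one-parameter groups of trace preserving automorphisms of $\CA$:
\[
(\sigma_wA)(\theta)=A(\theta+w)\quad\text{(translations)},\qquad
(\sigma_wA)_{mn}=e^{iw(n-m)}A_{mn}\quad\text{(gauge group)}.
\]
Given one of them and $y_0>0$, we call $A$ \emph{analytic} if $w\mapsto\sigma_wA$ extends holomorphically, in norm, to a strip wider than $|\Im w|\le y_0$. Then $\LD(\sigma_wA)$ is subharmonic and does not depend on $\Re w$. Hence
\begin{equation}\label{convex}
y\mapsto\LD(\sigma_{iy}A)\quad\text{is convex.}
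\end{equation}

\section{An estimate on the contact set}\label{sec_contact}

Fix one of the two groups, a height $y_0>0$, and an interval $I=[E_0-\varrho,E_0+\varrho]$. Let $A(z)\in\CA$, $|z-E_0|<2\varrho$, be a family with the following properties.
\begin{enumerate}
\item[(A1)] $\sigma_wA(z)$ is holomorphic in $(w,z)$, for $w$ in a strip wider than $|\Im w|\le y_0$.
\item[(A2)] $A(\bar z)=A(z)^*$ and $\|A'(z)+1\|\le\frac12$.
\item[(A3)] For $E\in I$, the operator $\sigma_{iy_0}A(E)$ has an inverse $R(E)\in\CA$.
\end{enumerate}
Let $\ell(E)$ be the value at $y=0$ of the tangent line at $y_0$ to the function $y\mapsto\LD(\sigma_{iy}A(E))$. By \eqref{convex}, $\LD(A(E))\geq\ell(E)$. We define the \emph{contact set}
\[
Z=\{E\in I:\ \LD(A(E))=\ell(E)\}.
\]

\begin{prop}\label{contact}
There is an absolute constant $C$ such that, for every analytic $W\geq0$,
\[
\int_Z\big|\Im\tau\big(R(E)\,\sigma_{iy_0}W\big)\big|\,dE\le C\,\tau(W).
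\]
\end{prop}

\begin{proof}
Fix $E\in I$. Let $K$ be analytic, with $\|\sigma_{iy_0}K\|$ small. Near the line $\Im w=y_0$, the function
\[
w\mapsto\tau\ln\big(1+(\sigma_wA(E))^{-1}\sigma_wK\big)
\]
is holomorphic and independent of $\Re w$, so it is constant. Therefore $\LD(\sigma_{iy}(A(E)+K))$ and $\LD(\sigma_{iy}A(E))$ differ by a constant near $y_0$, and so do their tangent lines. By \eqref{convex},
\begin{equation}\label{tangent}
\LD(A(E)+K)\geq\ell(E)+\Re\tau\big(R(E)\sigma_{iy_0}K\big)-O\big(\|\sigma_{iy_0}K\|^2\big).
\end{equation}

For $\Im z>0$ and small $\varepsilon>0$, put
\[
u_\varepsilon(z)=\LD(A(z)-i\varepsilon W)-\LD(A(z)).
\]
Apply \eqref{tangent} with $K=A(E\pm i\eta)-A(E)\mp i\varepsilon W$. The two operators $A(E)+K$ are adjoint to each other, so we may choose the better sign. Since $\LD$ is upper semicontinuous, we obtain
\begin{equation}\label{lower}
\liminf_{\eta\downarrow0}u_\varepsilon(E+i\eta)\geq\varepsilon\,\big|\Im\tau\big(R(E)\sigma_{iy_0}W\big)\big|-C'\varepsilon^2,\qquad E\in Z,
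\end{equation}
where $C'$ does not depend on $E$ or $\varepsilon$.

On the other hand, (A2) gives $\Im A(z)\le-\frac12\Im z$ on the upper half-disc. So for $s\geq0$ the function $F_s(z)=\tau\big(W(A(z)-isW)^{-1}\big)$ is holomorphic there, with
\[
\Im F_s\geq0,\qquad |F_s(z)|\le\frac{2\tau(W)}{\Im z},\qquad u_\varepsilon=\int_0^\varepsilon\Im F_s\,ds .
\]
Thus $u_\varepsilon$ is a non-negative harmonic function on the half-disc. Its Poisson representation gives, for small $\eta$,
\[
\int_Iu_\varepsilon(E+i\eta)\,dE\le C\varrho\,u_\varepsilon(E_0+i\varrho)\le2C\varepsilon\,\tau(W).
\]
Combine this with \eqref{lower} by Fatou's lemma, divide by $\varepsilon$, and let $\varepsilon\to0$.
\end{proof}

\section{Critical energies -- Proof of Theorem \ref{main}}\label{sec_main}

In this section $E_0$ is a critical energy and $\omega=\omega(E_0)\geq1$.

\subsection{The cocycle on a complex circle}

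By (G1), $L(E_0,y)=2\pi\omega y$ for small $y>0$. By (G2), the cocycle is uniformly hyperbolic at these heights. Let $\psi^u$ and $\psi^s$ be the solutions of $H_\theta\psi=E\psi$ that decay at $-\infty$ and at $+\infty$ respectively. The value $\psi_0^u$ cannot vanish for all $\theta$, since then $\psi^u_1$ would vanish too. The same holds for $\psi^s_0$. So we can choose a small $y_0>0$ such that, for $E=E_0$, neither vanishes on the circle $\Gamma=\{\Im\theta=y_0\}$. By (G3), the functions
\[
\mu(\theta,E)=\frac{\psi^u_1}{\psi^u_0},\qquad G(\theta,E)=\frac{\psi^u_0\psi^s_0}{\psi^u_0\psi^s_1-\psi^u_1\psi^s_0}
\]
are holomorphic and zero-free for $\theta$ near $\Gamma$ and $|E-E_0|\le3\varrho$, if $\varrho$ is small. We have
\begin{equation}\label{riccati}
\mu(\theta)+\mu(\theta-\alpha)^{-1}=E-V(\theta).
\end{equation}
Since $L(E,y)=\int_\T\ln|\mu(\theta+iy)|\,d\theta$, the winding number of $\mu$ on $\Gamma$ is $-\omega$. Write $\mu=e^{-2\pi i\omega\theta+\varphi}$ with $\varphi$ periodic, and put $\Lambda(E)=\int_\Gamma\varphi\,d\theta$. Then $\Lambda$ is holomorphic, and
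\begin{equation}\label{affine}
L(E,y)=\Re\Lambda(E)+2\pi\omega y\qquad\text{for $y$ near $y_0$}.
\end{equation}
Criticality means that $\Lambda_0=\Lambda(E_0)$ is purely imaginary. We shrink $\varrho$ so that $|\Re\Lambda|\le y_0$.

For a periodic function $F$ holomorphic near $\Gamma$, let $F_+$ and $F_-$ be the parts of its Fourier series with positive and with negative frequencies. They extend holomorphically above and below $\Gamma$ respectively. Solving the cohomological equation for finitely many Fourier modes, we write
\[
\varphi(\theta)=\Lambda+\gamma(\theta+\alpha)-\gamma(\theta)+r(\theta).
\]
Here $\gamma$ is a trigonometric polynomial, and $r=r_++r_-$ is a tail of the Fourier series of $\varphi$. If $\beta(\alpha)=0$ one could remove $r$ altogether. In general we put
\[
\rho=r_--(r_-)^*,\qquad \tilde r=r-\rho=r_++(r_-)^* .
\]
Then $\rho$ is holomorphic near the strip $|\Im\theta|\le y_0$, has mean zero, and is purely imaginary for real $\theta$ and $E$. The function $\tilde r$ has only positive frequencies. Define
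\[
A(E)=\hat U+\hat U^{-1}+V-E,\qquad \hat U=e^{\rho(\cdot,E)}U .
\]
We take the tail so far out that $|r|,|\rho|\le y_0$ on $\Gamma$ and that (A2) holds for $|z-E_0|<2\varrho$. Property (A1) holds for both groups.

For a function $F$ and $n\in\Z$, let $F^{(n)}$ be its Birkhoff sum, defined by $F^{(0)}=0$ and $F^{(n+1)}(\theta)=F^{(n)}(\theta)+F(\theta+n\alpha)$. Then
\begin{equation}\label{conj}
A(E)_{mn}=e^{\rho^{(n)}-\rho^{(m)}}(H-E)_{mn}.
\end{equation}
For real $\theta$ and $E$ this is a conjugation by a diagonal unitary matrix. So $\LD(A(E))=L(E)$.

Put $u=e^\gamma$, $v=G/u$ and $c_n(\theta)=e^{2\pi i\omega(n\theta+n(n-1)\alpha/2)}$. Normalize the solutions by $\psi^u_0=u(\theta)$ and $\psi^s_0=v(\theta)$. Their Wronskian is then one, so $\psi^u_n\psi^s_n=G(\theta+n\alpha)$. This gives
\begin{equation}\label{solutions}
\psi^u_n=e^{n\Lambda+r^{(n)}}c_n^{-1}\,u(\theta+n\alpha),\qquad
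\psi^s_n=e^{-n\Lambda-r^{(n)}}c_n\,v(\theta+n\alpha).
\end{equation}
Note that $|c_n|=e^{-2\pi\omega ny_0}$ on $\Gamma$.

\subsection{The two contact sets}

Let $I=[E_0-\varrho,E_0+\varrho]$.

\subsubsection*{Translations}
By \eqref{riccati}, near $\Gamma$ we have
\[
A(E)=-(1-\hat U^{-1}\mu^{-1})\,\mu\,(1-\mu^{-1}\hat U).
\]
At height $y$, the weighted shifts $\hat U^{-1}\mu^{-1}$ and $\mu^{-1}\hat U$ have spectral radius $e^{-L(E,y)}<1$, by unique ergodicity. Their positive powers have trace zero. So (A3) holds, and $\LD(\sigma_{iy}A(E))=L(E,y)$ near $y_0$. By \eqref{affine}, the contact set is
\[
Z_\omega=\{E\in I: L(E)=\Re\Lambda(E)\},
\]
and $L\geq\Re\Lambda$ on $I$. If $E\in I$ and $\omega(E)=\omega$, the convex function $L(E,\cdot)$ has the same slope at $0^+$ and at $y_0$. Hence $E\in Z_\omega$. By \eqref{conj}, the inverse $R$ has entries
\begin{equation}\label{Rtrans}
R_{0n}=e^{\rho^{(n)}}\psi^u_0\psi^s_n\quad(n\geq0),\qquad R_{0n}=e^{\rho^{(n)}}\psi^u_n\psi^s_0\quad(n<0),
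\end{equation}
where the right-hand sides are evaluated on $\Gamma$.

\subsubsection*{Gauge group}
Here
\[
\sigma_{iy}A(E)=e^y\hat U^{-1}\big(1+e^{-y}\hat U(V-E)+e^{-2y}\hat U^2\big).
\]
For large $y$ this operator is invertible and $\LD(\sigma_{iy}A(E))=y$. We use a large height $y_1$ in place of $y_0$ in Section \ref{sec_contact}. Then $\ell=0$, and the contact set is
\[
Z_0=\CZ\cap I .
\]
The inverse is strictly upper triangular. Its entries are therefore
\begin{equation}\label{Rgauge}
R_{0n}=e^{-ny_1}e^{\rho^{(n)}}s_n\quad(n\geq0),\qquad R_{0n}=0\quad(n<0),
\end{equation}
where $s$ solves $H_\theta s=Es$ with $s_0=0$ and $s_1=1$. Each $s_n$ is real on $\T$ and holomorphic on the strip $|\Im\theta|\le y_0$. On $\Gamma$ it equals $\psi^u_0\psi^s_n-\psi^s_0\psi^u_n$.

\subsection{The test operators}

The operator $T=e^{2\pi i\omega\theta}U$ is unitary, and $(T^{-n})_{n0}=c_n^{-1}$. For $m\geq1$ let $\chi_n=\max(1-|n|/m,0)$ and
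\[
F_m=\sum_n\chi_ne^{n\Lambda_0}T^{-n}.
\]
This is the Fej\'er kernel of the unitary operator $e^{\Lambda_0}T^{-1}$, so $F_m\geq0$. Let $f$ be periodic and holomorphic near $|\Im\theta|\le y_0$. Then $W=f^*F_mf\geq0$ is analytic for both groups, and
\begin{equation}\label{W}
\tau(W)=\|f\|_{L^2(\T)}^2,\qquad W_{n0}=\chi_ne^{n\Lambda_0}c_n^{-1}f(\theta)f^*(\theta+n\alpha).
\end{equation}
Let $\Psi_\omega(E;f)$ and $\Psi_0(E;f)$ be the traces in Proposition \ref{contact} for this $W$, for translations and for the gauge group respectively.

\begin{lemma}\label{Edep}
Let $f(\theta,E)$ be periodic in $\theta$ and holomorphic near $\{|\Im\theta|\le y_0\}\times\{|E-E_0|\le2\varrho\}$. Then
\[
\sup_m\int_{Z_j}\big|\Im\Psi_j(E;f(\cdot,E))\big|\,dE<\infty,\qquad j=0,\omega .
\]
\end{lemma}

\begin{proof}
For fixed $E$ and $m$ we have $\Im\Psi_j(E;f)=B_E(f,f)$ for a Hermitian form $B_E$, which is continuous for the supremum norm on the strip. Let $f,g$ be independent of $E$. By Proposition \ref{contact}, \eqref{W} and polarization,
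\[
\int_{Z_j}|B_E(f,g)|\,dE\le C\|f\|_{L^2(\T)}\|g\|_{L^2(\T)},
\]
with $C$ independent of $m$. Now expand $f(\cdot,E)=\sum_l(E-E_0)^lf_l$ and use $\sum_l\varrho^l\|f_l\|_{L^2(\T)}<\infty$.
\end{proof}

We now compute the two traces. For $n\in\Z$ put
\[
I_n=\int_\Gamma(uf)(\theta)\,e^{-\tilde r^{(n)}(\theta)}\,(vf^*)(\theta+n\alpha)\,d\theta .
\]
By \eqref{solutions}, \eqref{Rtrans} and \eqref{W},
\begin{equation}\label{Psi1}
\Psi_\omega=\sum_{n\geq0}\chi_ne^{n(\Lambda_0-\Lambda)}I_n+O(1).
\end{equation}
Indeed, the terms with $n<0$ contain the factor $c_n^{-2}$, and are $O(e^{-(4\pi\omega-3)y_0|n|})$. Next, by \eqref{Rgauge} and \eqref{W},
\[
\overline{\Psi_0}=\sum_{n\geq0}\chi_ne^{-n\Lambda_0}\int_\T e^{-\rho^{(n)}}s_n\,c_n\,f^*(\theta)f(\theta+n\alpha)\,d\theta .
\]
Move the contour to $\Gamma$ and insert $s_n=\psi^u_0\psi^s_n-\psi^s_0\psi^u_n$. The first product yields the factor $c_n^2$, and is summable as before. The second gives
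\begin{equation}\label{Psi0}
\overline{\Psi_0}=-\sum_{n\geq0}\chi_ne^{n(\Lambda-\Lambda_0)}I_{-n}+O(1).
\end{equation}
For $f$ as in Lemma \ref{Edep}, both error terms are uniform in $m$ and in $E\in I$.

\subsection{Choice of the test function}

We choose $f$ so that $I_n$ can be computed exactly. Let $x=e^{2\pi i\theta}$, and let $\mathbb D$ be the closed disc $|x|\le e^{-2\pi y_0}$ bounded by $\Gamma$. Write $v=x^\nu e^{\gamma'}$, with $\nu\in\Z$ and $\gamma'$ periodic, and put
\[
f_0=\exp\big(-\gamma_--(\gamma'_-)^*\big).
\]
This function is as in Lemma \ref{Edep}. Both $uf_0$ and $x^{-\nu}vf_0^*$ are holomorphic and zero-free on $\mathbb D$.

Since $\tilde r$ has only positive frequencies, the equation $\tilde\gamma(\theta+\alpha)-\tilde\gamma(\theta)=\tilde r(\theta)$ has a solution as a formal power series in $x$ without constant term. It may diverge. Consider the formal series
\[
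a=e^{\tilde\gamma}uf_0=\sum_{k\geq0}a_kx^k,\qquad b=e^{-\tilde\gamma}vf_0^*=\sum_{k\geq\nu}b_kx^k .
\]
Their coefficients are holomorphic in $E$, and $a_0b_\nu\neq0$.

Take $f=pf_0$, where $p$ is a trigonometric polynomial. The integrand of $I_n$ is then meromorphic on $\mathbb D$, with no pole except at $0$. So $I_n$ is the constant term of its Laurent series, which is the formal series $(pa)(\theta)\,(p^*b)(\theta+n\alpha)$. Therefore
\begin{equation}\label{In}
I_n=\sum_k\kappa_k(E)\,e^{2\pi ikn\alpha},\qquad\kappa_k=(pa)_{-k}\,(p^*b)_k ,
\end{equation}
where $k$ runs over a finite set that does not depend on $n$ or $E$.

\begin{lemma}\label{indep}
For a suitable $p$, the number $\kappa_0(E_0)$ takes any prescribed complex value.
\end{lemma}

\begin{proof}
Let $E=E_0$. It suffices to show that the non-zero linear functionals $p\mapsto(pa)_0$ and $p\mapsto\overline{(p^*b)_0}$ are independent. Suppose they are proportional. Testing with $p=x^{-k}$ shows that $a_k$ is a fixed multiple of $\overline{b_{-k}}$. Hence $a$ is a polynomial, and $\tilde u=a/f_0$ is holomorphic on the strip $|\Im\theta|\le y_0$. The formal identity
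\[
a(\theta+\alpha)\,(uf_0)(\theta)=e^{\tilde r(\theta)}a(\theta)\,(uf_0)(\theta+\alpha)
\]
now holds between functions on $\mathbb D$. It says that on $\Gamma$
\[
\mu(\theta)=e(\theta)\frac{\tilde u(\theta+\alpha)}{\tilde u(\theta)},\qquad e(\theta):=e^{\Lambda_0-2\pi i\omega\theta+\rho(\theta)} .
\]
By \eqref{riccati} and analytic continuation, the column vector $X(\theta)=\big(\tilde u(\theta),\,\tilde u(\theta-\alpha)/e(\theta-\alpha)\big)$ satisfies
\[
S^V_{E_0}(\theta)X(\theta)=e(\theta)X(\theta+\alpha),\qquad\theta\in\T .
\]
On $\T$ the function $e$ is unimodular, with winding number $-\omega\neq0$. By minimality of the rotation, $X$ has no zero on $\T$ and $\det(X,\bar X)$ is constant.

If this constant is not zero, the matrix $(\Re X,\Im X)$ conjugates $S^V_{E_0}$ to a cocycle of rotations of degree $\pm\omega$. This is impossible, because $S^V_{E_0}$ is homotopic to a constant.

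If the constant is zero, each $X(\theta)$ is a complex multiple of a real vector. Then $q=X_1^2+X_2^2$ has no zero on $\T$, and $e(\theta)^2q(\theta+\alpha)/q(\theta)>0$. Taking winding numbers gives $\omega=0$, again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Phi_m(\zeta)=\sum_{n\geq0}\chi_n\zeta^n$. For $|\zeta|\le1$ we have $|\Phi_m(\zeta)|\le2/|1-\zeta|$, and $|\Phi_m(\zeta)|\to1/|1-\zeta|\in(0,\infty]$ as $m\to\infty$. Put $\zeta_k=e^{2\pi ik\alpha+\Lambda_0-\Lambda(E)}$. By \eqref{Psi1}, \eqref{Psi0} and \eqref{In},
\[
\Psi_\omega=\sum_k\kappa_k\Phi_m(\zeta_k)+O(1),\qquad\overline{\Psi_0}=-\sum_k\kappa_k\Phi_m(\zeta_k^{-1})+O(1).
\]
On $Z_\omega$ we have $\Re\Lambda=L\geq0$, so $|\zeta_k|\le1$. On $Z_0$ we have $\Re\Lambda\le L=0$, so $|\zeta_k^{-1}|\le1$.

By Lemma \ref{indep}, choose one polynomial $p$ with $\kappa_0(E_0)=1$, and another whose coefficient $\kappa_0'$ satisfies $\kappa_0'(E_0)=i$. Let $I'\subset I$ be a small interval centered at $E_0$. On $I'$, the finitely many $\zeta_k$ with $k\neq0$ stay away from $1$, so these terms are $O(1)$. Also $|\Im\kappa_0\xi|+|\Im\kappa_0'\xi|\geq|\xi|/2$ for all $\xi\in\C$. Lemma \ref{Edep} and Fatou's lemma now give
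\[
\int_{Z_\omega\cap I'}\frac{dE}{|1-e^{\Lambda_0-\Lambda(E)}|}+\int_{Z_0\cap I'}\frac{dE}{|1-e^{\Lambda(E)-\Lambda_0}|}<\infty .
\]
Since $|\Lambda(E)-\Lambda_0|\le C|E-E_0|$, both $Z_\omega$ and $Z_0$ are sparse at $E_0$. This proves the first assertion, and the case in which $L=0$ on $\Sigma$ near $E_0$.

If $\omega(E_0)=1$, then $\omega(E)\le1$ near $E_0$ by (G1). The energies of $\Sigma$ with $\omega(E)=0$ belong to $\CZ$ by (G2). So $\Sigma$ is sparse at $E_0$.
\end{proof}

\section{Homogeneous spectrum}\label{sec_homog}

\subsection{Proof of Theorem \ref{homog}}

We first show that a sparse point rules out exponential decay of the gaps.

\begin{lemma}\label{gaps}
Let $\alpha\in\R\setminus\Q$. If $|G_k|\le Ce^{-\vartheta|k|}$ for some $C,\vartheta>0$ and all $k\ne0$, then $\Sigma$ is not sparse at any of its points.
\end{lemma}

\begin{proof}
Suppose that $\Sigma$ is sparse at $E_0\in\Sigma$, and let $\epsilon_K=e^{-\vartheta K/2}$. In the interval $(E_0-\epsilon_K,E_0+\epsilon_K)$, the spectrum and the gaps with $|k|>K$ have total measure $o(\epsilon_K)$. So for large $K$, each half of the interval meets a component of $\R\setminus\Sigma$ with label $|k|\le K$. Here the unbounded components have label $0$. The values of $N$ on these two components are different, because $E_0$ lies in the support of $dN$. Hence
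\[
N(E_0+\epsilon_K)-N(E_0-\epsilon_K)\geq d_{2K},\qquad d_K:=\min_{1\le j\le K}\|j\alpha\|_\T .
\]
The left-hand side is summable in $K$, since $\ln|E-E_0|$ is $dN$-integrable by the Thouless formula. The sequence $d_K$ is non-increasing, so it follows that $Kd_K\to0$. But $d_{q-1}\geq1/(2q)$ for every continued fraction denominator $q\geq2$ of $\alpha$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{homog}]
If $V$ is acritical, then $\CZ$ is the set of subcritical energies. It is compact, and it is open in $\Sigma$ by (G1) and (G2). So it is homogeneous by Theorem \ref{known}(1). The other implications that start from acriticality or subcriticality are contained in Theorem \ref{known}.

Conversely, let $E_0$ be a critical energy. By Theorem \ref{main}, $\CZ$ is sparse at $E_0\in\CZ$, so it is not homogeneous. Under the assumptions of (2) or (3), $\Sigma$ is sparse at $E_0$. Then $\Sigma$ is not homogeneous, and by Lemma \ref{gaps} the gaps do not decay exponentially.
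\end{proof}

\subsection{Proof of Theorem \ref{example}}

The point is that decreasing the coupling can destroy subcriticality. We use a chain of narrow wells whose strength and offset vary slowly, in such a way that the bound state does not move at coupling one.

\begin{lemma}\label{path}
There are $q\geq2$ and a continuous family $V_s$, $0\le s\le1$, of real trigonometric polynomials of bounded degree with the following property. For every irrational $\alpha$ close to $1/q$, all $V_s$ and all $\lambda V_0$ with $0\le\lambda\le1$ are subcritical, but $\frac34V_1$ is not.
\end{lemma}

\begin{proof}
We choose, in this order, a large number $K$, a Fej\'er kernel $\phi$ of high order, and a large integer $q$. Put $\delta=e^{-K/2}$, $\varepsilon=K/q$, and
\[
g(t)=2+s\delta\cos2\pi t,\qquad e(t)=\tfrac14g(t)^2-1,\qquad V_s(\theta)=\varepsilon^2\Big(e(q\theta)-\frac{g(q\theta)\phi(\theta)}{K}\Big).
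\]
Consider first the potential $\lambda V_s$, $0\le\lambda\le1$, at the frequency $1/q$. Let $\Delta(E,t)$ be the trace of the $q$-step transfer matrix at the phase $t/q$, where $|\Im t|\le1$. It is $1$-periodic in $t$. The spectrum consists of the $E$ with $|\Delta(E,t_0)|\le2$ for some real $t_0$. The number $qL(E,y)$ is the mean over $\Im t=qy$ of the logarithm of the spectral radius of that matrix, and this radius differs from $|\Delta|$ by at most one.

\emph{The limit model.} As $q\to\infty$, the function $(\mp1)^q\Delta(\mp(2-\varepsilon^2\CE),t)$ converges to the discriminant of the $K$-periodic equation
\[
-\psi''(x)\pm\lambda\big(e(t)-g(t)K^{-1}\phi(x/K)\big)\psi(x)=\CE\psi(x).
\]
As $\phi$ tends to the Dirac mass, this converges in turn to the Kronig--Penney discriminant $D_{\pm\lambda}$, where
\[
D_\lambda(\CE,t)=2\cosh\kappa K-\lambda g\,\frac{\sinh\kappa K}{\kappa},\qquad\kappa^2=\lambda e-\CE .
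\]
Given $K$, we choose $\phi$ and then $q$ so that the total error is at most one, for $|\CE|\le400$, $|\Im t|\le1$ and $s,\lambda\in[0,1]$.

We claim that if $K$ is large, and if $s=0$ or $\lambda=\pm1$, then
\begin{equation}\label{flat}
|D_\lambda(\CE,t)|\le2|D_\lambda(\CE,t_0)|+1\qquad(\CE\in[-400,400],\ t_0\in\R,\ |\Im t|\le1).
\end{equation}
For $s=0$ nothing depends on $t$. For $\CE\geq-1/9$ we have $D_\lambda(\CE,t)-D_\lambda(\CE,t_0)=O(\delta K^3e^{K/3})=o(1)$ as $K\to\infty$. For $\CE\le-1/9$ we take $\kappa=\sqrt{-\CE}+O(\delta)$ and get
\begin{equation}\label{deep}
D_\lambda=e^{\kappa K}\Big(1-\frac{\lambda g}{2\kappa}\Big)+o(1).
\end{equation}
The bracket equals $1+g/(2\kappa)$ for $\lambda=-1$, and $(-1-\CE)/(\kappa(\kappa+g/2))$ for $\lambda=1$. In both cases the main term depends on $t$ only through a factor $1+O(K\delta)$. This proves \eqref{flat}.

\emph{Subcritical potentials.} Let $s=0$ or $\lambda=1$. For large $q$, the sum of the moduli of the potential over a period is at most $4\varepsilon$. On a period one has $\sup|\psi_n|^2\le q^{-1}\|\psi\|^2+2\|\psi\|\|\nabla\psi\|$. Hence the spectrum lies in $|E|\le2+20\varepsilon^2$.

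If $|E|\le2-400\varepsilon^2$, write $E=2\cos k$, so that $|\sin k|\geq14\varepsilon$. In the eigenbasis of the free transfer matrix we obtain $|\Delta(E,t)|\le2\exp(4\varepsilon/|\sin k|)\le3$. For the other energies in the spectrum, \eqref{flat} gives $|\Delta(E,t)|\le8$. Thus
\[
L(E,1/q)\le q^{-1}\ln9<2\pi/q
\]
on the spectrum. By (G4) and compactness, the strict inequality holds on the spectrum for all $\alpha$ near $1/q$ and all the potentials considered. For irrational $\alpha$ we have $L(E,1/q)\geq2\pi\omega(E)/q$. So $\omega(E)=0$, and these potentials are subcritical.

\emph{The potential $\frac34V_1$.} Take $s=1$, $\lambda=3/4$ and $\CE=-\lambda^2$, and put $E_*=-2+\varepsilon^2\CE$. Then $\kappa^2-\lambda^2g^2/4=\lambda(1-\lambda)e$, and \eqref{deep} gives
\[
(-1)^q\Delta(E_*,t)=\tfrac16e^{K/4}\big(\cos2\pi t+o(1)\big),\qquad K\to\infty .
\]
So $\Delta(E_*,\cdot)$ has a real zero, and $E_*$ is in the spectrum at the frequency $1/q$. At the heights $y=1/(2q)$ and $y=1/q$ the cocycle is uniformly hyperbolic, with $qL(E_*,y)=K/4+O(1)$. By (G3) and (G4), for irrational $\alpha$ near $1/q$ there is an energy $E$ of the spectrum, close to $E_*$, with $2L(E,1/(2q))-L(E,1/q)>0$. By convexity $L(E)>0$.
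\end{proof}

\begin{proof}[Proof of Theorem \ref{example}]
Fix $\alpha$ as in Lemma \ref{path}. The pairs $(s,\lambda)\in[0,1]^2$ for which $\lambda V_s$ is not subcritical form a non-empty compact set. It does not meet the sides $s=0$, $\lambda=0$ and $\lambda=1$. Let $(s_1,\lambda_1)$ be a point of this set with minimal $s_1$, and put $V=V_{s_1}$.

For $0\le\lambda\le1$, the potential $\lambda V$ is a limit of subcritical potentials. By (G1) and (G4), its Lyapunov exponent vanishes on its spectrum. The same holds for $-\lambda V$, by the substitution $\psi_n\mapsto(-1)^n\psi_n$. Since $\lambda_1V$ is not subcritical, it has a critical energy. By Theorem \ref{main} its spectrum is not homogeneous.
\end{proof}

\section{Deift's conjecture -- Proof of Theorem \ref{deift}}\label{sec_deift}

We shall derive Theorem \ref{deift} from Theorem \ref{main} and the following criterion.

\begin{theorem}\label{criterion}
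Let $\alpha\in\R\setminus\Q$. If $\{H_\theta^f:f\in\R[x]\}$ is relatively compact in norm, then $L=0$ on $\Sigma$, and $\Sigma$ is not sparse at any of its points.
\end{theorem}

\subsection{The flows}

We consider Jacobi matrices with $a_n\geq0$ and spectrum $\Sigma$, and real functions $f$ holomorphic near $[\min\Sigma,\max\Sigma]$. The entries of $f(J)$ decay exponentially away from the diagonal. So the equation in \eqref{lax} is a smooth isospectral differential equation in $\ell^\infty\times\ell^\infty$. Its solutions are global, and depend continuously on $J$ and $f$. In coordinates it reads
\begin{equation}\label{coord}
\dot a_n=a_n\big(f(J)_{n+1,n+1}-f(J)_{nn}\big),\qquad\dot b_n=2a_nf(J)_{n,n+1}-2a_{n-1}f(J)_{n-1,n}.
\end{equation}

We recall the classical solution by factorization (see \cite{DLT}). Let $B=f(J)+f(J)_>-f(J)_<$ along the solution, and solve $\dot P=BP$ with $P(0)=1$. Then $P$ and $P^{-1}$ are bounded and upper triangular, with positive diagonal, and $J(t)=PJ(0)P^{-1}$. Since $B+B^*=2f(J)$, we get $P^*P=e^{2tf(J(0))}$. Such a factorization is unique, and therefore $(J^f)^g=J^{f+g}$. At time one,
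\begin{equation}\label{chol}
a_n^f=a_n\frac{P_{n+1,n+1}}{P_{nn}},\qquad P_{nn}^{-2}=\big\langle(\Pi_ne^{2f(J)}\Pi_n)^{-1}\delta_n,\delta_n\big\rangle ,
\end{equation}
where $\Pi_n$ is the projection onto the sites $\le n$, and the inverse is taken on its range.

The flows commute with the shift. Hence $H_\theta^f$ has entries $a(\theta+n\alpha)$ and $b(\theta+n\alpha)$ for some pair $(a,b)\in C(\T)^2$ depending on $f$. By \eqref{coord}, $a>0$ and $\int\ln a=0$. The density of states is conserved, because $\tau$ is a trace. By the Thouless formula for Jacobi matrices, the Lyapunov exponent is conserved too.

Under the assumption of Theorem \ref{criterion}, the closure of the set of these pairs is compact in $C(\T)^2$. Let $\CX$ be the set of all matrices with entries $a(\theta+n\alpha)$, $b(\theta+n\alpha)$, where $(a,b)$ is in that closure and $\theta\in\T$. Then $\CX$ is compact in norm. It is invariant under all the flows above, by Runge's theorem. Its elements have spectrum $\Sigma$ and density of states $dN$. A priori, some of their entries $a_n$ may vanish, in which case the matrix splits into irreducible blocks.

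\begin{lemma}\label{noeig}
An irreducible block of $J\in\CX$ with at least two sites has no eigenvalue.
\end{lemma}

\begin{proof}
Let $J$ be given by $(a,b)$ and $\theta$. Let $\psi$ be a real unit eigenvector of such a block, with eigenvalue $E_1$. Fix $c>0$. Choose real polynomials $f_j$, uniformly bounded on $\Sigma$, such that $e^{2f_j}\to1+c\,\mathbf 1_{\{E_1\}}$ pointwise on $\Sigma$. By compactness we may assume that $a^{f_j}$ converges uniformly to a continuous function $a'$. At every phase, $e^{2f_j}$ of the corresponding matrix converges strongly, so we can pass to the limit in \eqref{chol}.

Since $dN$ has no atoms, $E_1$ is not an eigenvalue for almost every phase. Hence $a'=a$ almost everywhere, and so everywhere.

At the phase $\theta$, the limit of $e^{2f_j(J)}$ on the block is $1+c\,\psi\psi^*$, because eigenvalues of irreducible Jacobi matrices are simple. With $\Theta_n=\sum_{k\le n}\psi_k^2$, this gives $P_{nn}^2\to(1+c\Theta_n)/(1+c\Theta_{n-1})$. Let $n$ and $n+1$ be sites of the block. Then $a'=a$ forces
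\[
(1+c\Theta_n)^2=(1+c\Theta_{n-1})(1+c\Theta_{n+1}).
\]
As $c$ is arbitrary, $\Theta_{n-1}=\Theta_n=\Theta_{n+1}$. Thus $\psi_n=\psi_{n+1}=0$, and $\psi=0$.
\end{proof}

\subsection{The second variation}

Let $J_\pm$ be the restrictions of $J$ to the sites $\pm n\geq1$. Put
\[
M_+(z)=a_0^2\,(J_+-z)^{-1}_{11},\qquad M_-(z)=a_{-1}^2\,(J_--z)^{-1}_{-1,-1},\qquad G_{mn}(z)=(J-z)^{-1}_{mn}.
\]
From now on we use the notation
\[
G=G_{00},\qquad Y=1/G=b_0-z-M_+-M_-,\qquad D=M_+-M_- ,
\]
\[
s=a_0^2+a_{-1}^2,\qquad d=a_0^2-a_{-1}^2,\qquad Q=s+\tfrac12b_0^2,\qquad\Omega=Y^2-(z-b_0)^2+2s .
\]
At infinity, $\Omega=O(1/z)$ and $D=-d/z+O(z^{-2})$. We write $F[z,w]=(F(z)-F(w))/(z-w)$. For non-real $w$, let $\partial_w$ be the derivative along the vector field \eqref{coord} with $f(x)=1/(x-w)$. Here the vector field is extended to complex $f$ by linearity.

\begin{lemma}\label{hessian}
On $\CX$ we have
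\[
\partial_zb_0=-2G(z)D(z),\qquad\partial_zQ=-2G(z)\big(zD(z)+d\big).
\]
At a point where $\partial_zQ=0$ for all $z$,
\[
\partial_w\partial_zQ=2G(z)G(w)\,h[z,w],\qquad h(z):=z\Omega(z)+d^2/z .
\]
\end{lemma}

\begin{proof}
The first two formulas follow from \eqref{coord} and the identities $a_0G_{01}=-GM_+$ and $a_0^2G_{11}=M_++GM_+^2$, together with their analogues on the left.

Next we derive the Riccati equation for $M_\pm$. (For polynomial flows, compare \cite[Chapter 12]{Te}.) By continuity we may assume here that all $a_n>0$. Let $\psi$ be the solution of $J\psi=z\psi$ that is square summable at $+\infty$. Let $M_n=-a_n\psi_{n+1}/\psi_n$, so that $M_0=M_+$. Since $P$ is upper triangular, this solution evolves by $\dot\psi=B\psi$. The resolvent identity on the half-line gives
\[
\partial_w\ln\psi_n=G_{nn}(w)\big(1+2M_n[z,w]\big).
\]
With \eqref{coord} we get
\[
\partial_w\ln M_+(z)=2G_{11}(w)\big(1+M_1[z,w]\big)-2G(w)\big(1+M_+[z,w]\big).
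\]
The relation $a_0^2/M_+=b_1-z-M_1$ gives $1+M_1[z,w]=a_0^2M_+[z,w]/(M_+(z)M_+(w))$. Using the formula for $G_{11}$, we obtain the equation for $M_+$ below. The one for $M_-$ follows by the reflection $n\mapsto-n$, which reverses time:
\[
\partial_wM_\pm(z)=\pm2M_\pm[z,w]\mp2G(w)\Big(M_\pm(z)+(z-w)M_\pm[z,w]^2\Big).
\]
Subtract the two equations and insert $M_++M_-=b_0-z-Y$. The result is
\[
Y(w)\,\partial_wD(z)=-\Omega[z,w]-(z-w)D[z,w]^2 .
\]
Multiplying by $-z$ and letting $z\to\infty$ gives $Y(w)\,\partial_wd=-\Omega(w)+D(w)^2$.

If $\partial_zQ=0$ for all $z$, then $D(z)=-d/z$. At such a point the last two formulas yield
\[
Y(w)\,\partial_w\big(zD(z)+d\big)=-z\Omega[z,w]-\Omega(w)+\frac{d^2}{zw}=-h[z,w].
\]
This proves the lemma.
\end{proof}

Suppose that $Q$ attains its minimum over $\CX$ at $J$. The real flows $c\,\partial_z+\bar c\,\partial_{\bar z}$ with $c=1$ and $c=i$ preserve $\CX$. Their first derivatives give $\partial_zQ=0$, and the sum of their second derivatives gives $\partial_{\bar z}\partial_zQ\geq0$. Since $h[z,\bar z]=\Im h(z)/\Im z$, the function $h$ is then a Herglotz function. The same reasoning applies at a maximum, with the opposite sign. The origin of the energy axis is arbitrary, and we shall choose it as convenient.

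\subsection{Proof of Theorem \ref{criterion}}

We use three standard results.
\begin{itemize}
\item A bounded half-line Jacobi matrix with $\liminf a_n=0$ has no absolutely continuous spectrum \cite{Do}.
\item Every right limit of a bounded half-line Jacobi matrix with $\inf a_n>0$ is reflectionless, and so has absolutely continuous spectrum, on the essential support of the absolutely continuous spectrum of that matrix \cite{Re}.
\item For an ergodic family of Jacobi matrices with $\inf a_n>0$, this essential support is almost surely the zero set of the Lyapunov exponent, and $\Re G(x+i0)=0$ almost everywhere on it (Ishii--Pastur--Kotani; see \cite[Chapter 5]{Te}).
\end{itemize}

\emph{Step 1: $L=0$ on $\Sigma$, and every open interval that meets $\Sigma$ meets it in positive measure.}
Let $J\in\CX$ maximize $s$, and choose the origin so that $b_0=0$ at $J$. Then $\partial_zQ=\partial_zs=0$, and Lemma \ref{hessian} gives
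\[
\partial_w\partial_zs=\partial_w\partial_zQ-\partial_wb_0\,\partial_zb_0=2G(z)G(w)\,\tilde h[z,w],\qquad\tilde h=z\Omega+3d^2/z .
\]
So $-\tilde h$ is a Herglotz function. Let $I$ be a compact interval not containing $0$. By Kolmogorov's theorem, $\int_I|\tilde h(x+i\eta)|^{3/4}dx$ is bounded as $\eta\downarrow0$. Hence so is $\int_I|Y(x+i\eta)|^{3/2}dx$. It follows that the measures of $M_+$ and $M_-$ are absolutely continuous on $\R\setminus\{0\}$.

Since $s\geq2$, the block that contains the site $0$ has at least two sites. By Lemma \ref{noeig} it is infinite. Say that it is infinite to the right; the other case is symmetric. Then $a_0>0$, and $\delta_1$ is cyclic for $J_+$. By almost periodicity, the essential spectrum of $J_+$ is $\Sigma$. So the essential support $S$ of the absolutely continuous spectrum of $J_+$ has positive measure in every open interval that meets $\Sigma$.

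By the first result above, the function $a$ that defines $J$ is positive. Thus $\int\ln a=0$, and the Lyapunov exponent of this family is $L$. By the other two results, $L=0$ almost everywhere on $S$. Since $L$ is continuous, it vanishes on $\Sigma$.

\smallskip
\emph{Step 2: the Krein function.}
For $J\in\CX$ let $\xi(x)=\pi^{-1}\arg G(x+i0)\in[0,1]$. It depends continuously on $J$ in the weak-$*$ topology, and takes the values $0$ and $1$ almost everywhere off $\Sigma$. By Step 1 and Kotani's theorem, $\xi=1/2$ almost everywhere on $\Sigma$ for a dense set of $J\in\CX$, and hence for all of them. In particular, $\delta_0$ is never an eigenvector. By Lemma \ref{noeig}, the measure of $G$ has no atoms, for any $J\in\CX$.

We claim that for every $E_0\in\Sigma$ there is $J\in\CX$ with
\begin{equation}\label{aligned}
\xi=\mathbf 1_{(E_0,\infty)}\qquad\text{almost everywhere on }\R\setminus\Sigma .
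\end{equation}
The set of such $E_0$ is closed. So by Step 1 we may assume that $\Sigma$ has positive measure in every one-sided neighborhood of $E_0$. Take $E_0$ as the origin, and let $J$ minimize $Q$. Then $h$ is a Herglotz function.

As $z=i\eta\to0$, the function $zY$ tends to a real number $c$, and $-zh\to-c^2-d^2$. The last limit is the mass of the measure of $h$ at $0$, so $d=0$. Consequently $k(z):=zY(z)^2$ is the sum of a real monic cubic and of the Herglotz function $h$, which is holomorphic at infinity. This implies
\begin{equation}\label{factor}
k(z)=(z-x_0)^2g(z),\qquad x_0\in\R,\quad g\text{ a Herglotz function}.
\end{equation}

Formula \eqref{factor} is a case of the factorization of generalized Nevanlinna functions \cite{DLLS}. Here is a direct proof. Approximate the measure of $h$ by measures with finitely many atoms. If there are $m$ atoms, the corresponding rational function has $m+3$ zeros. It runs from $-\infty$ to $+\infty$ on each of the $m+1$ intervals into which its poles divide $\R$. So either it has a pair of non-real zeros $\zeta,\bar\zeta$, or one interval contains three zeros, and we let $\zeta$ be the middle one. After division by $(z-\zeta)(z-\bar\zeta)$, the zeros and poles are real and interlace, so the quotient is a Herglotz function. The numbers $\zeta$ stay bounded, and we pass to the limit along a subsequence. The limit of $\zeta$ is real, because $k$ has no zeros in the upper half-plane.

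Take arguments in \eqref{factor}. Comparing the two sides at $i\infty$, we find $\arg z+2\arg(-Y)=2\arg(z-x_0)+\arg g$. On the real axis $\arg(-Y)=\pi(1-\xi)$. Therefore, almost everywhere,
\[
0\le\mathbf 1_{x<0}+2(1-\xi(x))-2\cdot\mathbf 1_{x<x_0}\le1 .
\]
Between $0$ and $x_0$ this forces $\xi\in\{0,1\}$. Since $\xi=1/2$ on $\Sigma$, our choice of $E_0$ gives $x_0=0$. Then $\xi\le1/2$ for $x<0$, and $\xi\geq1/2$ for $x>0$. This proves \eqref{aligned}.

\smallskip
\emph{Step 3: conclusion.}
Let $E_0\in\Sigma$, and let $J$ satisfy \eqref{aligned}. The exponential representation of $G$ reads
\[
(E_0-z)G(z)=\exp\Big(-\frac12\int_\Sigma\frac{\operatorname{sgn}(x-E_0)}{x-z}\,dx\Big).
\]
Put $z=E_0+i\eta$ and let $\eta\downarrow0$. We find that the measure of $G$ gives the point $E_0$ the mass
\[
\exp\Big(-\frac12\int_\Sigma\frac{dx}{|x-E_0|}\Big).
\]
By Step 2 this mass is zero. So $\Sigma$ is not sparse at $E_0$. \qed

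\subsection{Application of the criterion}

\begin{proof}[Proof of Theorem \ref{deift}]
The implication $(1)\Rightarrow(2)$ is Theorem \ref{known}(2), and $(2)\Rightarrow(3)$ follows from Baire's theorem.

Assume (4). By Theorem \ref{criterion}, $\Sigma=\CZ$, and this set is not sparse at any of its points. By Theorem \ref{main} there is no critical energy. So (1) holds.

Assume (3). Let $\mathbf x^f\in C(\T)^2$ be the pair that defines $H^f_\theta$. For $j,m\geq1$, let $\mathcal F_{j,m}$ be the set of real entire $f$ such that, for all $t\in\R$, the oscillation of $\mathbf x^{tf}$ on every arc of length $1/m$ is at most $1/j$. These sets are closed and invariant under multiplication by scalars. The union of their boundaries is meager. So there is $f$ outside this union for which the solution is almost periodic.

The family $\{\mathbf x^{tf}\}_{t\in\R}$ is then relatively compact, hence equicontinuous. Given $j$, it follows that $f$ is an interior point of $\mathcal F_{j,m}$ for some $m$. Almost periodicity also provides times $t_l\to\infty$ with $\mathbf x^{t_lf}\to\mathbf x^0$.

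Let $g$ be a real polynomial. For large $l$ we have $f+g/t_l\in\mathcal F_{j,m}$. So $\mathbf x^{t_lf+g}=(\mathbf x^{t_lf})^g$ has oscillation at most $1/j$ on arcs of length $1/m$. The same is true of its limit $\mathbf x^g$, and $m$ does not depend on $g$. Thus the orbit of the hierarchy is equicontinuous. It is bounded because the flows are isospectral, and (4) follows from the Arzel\`a--Ascoli theorem.
\end{proof}

\end{document}
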